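# Varieties of Poincaré–Birkhoff–Witt deformations and Vergne's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Bbbk$ be an algebraically closed field of characteristic $0$. We prove Vergne's conjecture that no nilpotent Lie algebra of dimension $n\geq 2$ over $\Bbbk$ is rigid. This follows from a dimension theorem: every non-perfect Lie algebra of dimension $n$ lies in an irreducible family of dimension exactly $n^2-n$, obtained by fixing an ideal of codimension one and varying a derivation. The same holds, with $n^2-1$ in place of $n^2-n$, in the variety of all Poincaré–Birkhoff–Witt deformations of the polynomial algebra.

We deduce that every rigid non-perfect Lie algebra has the same dimension as its algebra of derivations. We also show that the enveloping algebra of a nilpotent Lie algebra of dimension $\geq 2$ moves in a nontrivial family of enveloping algebras over $\Bbbk[t]$. Finally, we construct a rigid solvable Lie algebra with nonzero centre.

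## 1. Introduction

### 1.1. Background and motivation

Once a basis is fixed, algebras of a given kind become the points of an affine variety, and changing the basis moves a point along an orbit. An algebra is *rigid* if its orbit is open. Deciding which algebras are rigid is one of the original problems of algebraic deformation theory [Ger64, NR67].

Barmeier and Wang [BW20, Ch. 9] study such varieties for algebras presented by reduction systems. In particular, their Maurer–Cartan equation cuts out a variety $V_<$ of Poincaré–Birkhoff–Witt (PBW) deformations, whose tangent vectors are $2$-cocycles. Cocycles may be obstructed, however, so this description does not by itself decide whether an algebra has an actual deformation.

The difficulty already appears for the polynomial algebra in $n$ variables. Here $V_<$ parametrizes Lie brackets together with a scalar $2$-cocycle [Sri61], and it contains the variety $\mathcal L_n$ of $n$-dimensional Lie algebras. A Lie algebra $\mathfrak g$ with $\mathrm H^2(\mathfrak g,\mathfrak g)=0$ is rigid [NR67], but the converse fails [Ric67]. Thus Dixmier's theorem [Dix55] that $\mathrm H^2(\mathfrak g,\mathfrak g)\neq0$ for nilpotent $\mathfrak g$ of dimension $\geq2$ does not settle the following conjecture, which goes back to Vergne [Ver70].

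**Conjecture (Vergne).** *No complex nilpotent Lie algebra of dimension $n\geq2$ is rigid in $\mathcal L_n$.*

The closest earlier work is that of Carles [Car84]. He proved that a rigid Lie algebra with non-nilpotent radical satisfies $\dim\operatorname{Der}\mathfrak g=\dim\mathfrak g$. He also showed that a rigid nilpotent Lie algebra of dimension $\geq 2$ could only have nilpotent derivations. Grunewald and O'Halloran [GO93] studied deformations obtained from a derivation of an ideal of codimension one. Herrera-Granada and Tirao [HT16] used these to show that a nilpotent Lie algebra with a nonzero semisimple derivation is a degeneration of another Lie algebra.

The remaining case is that in which $\mathfrak g$ and all its ideals of codimension one have only nilpotent derivations. It has been treated in low dimensions and for special classes, see for example [TV19]. To our knowledge it has been open in general.

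### 1.2. Main results

Throughout, $\Bbbk$ is an algebraically closed field of characteristic $0$. For a Lie algebra $\mathfrak g$ write $d(\mathfrak g)=\dim\mathfrak g/[\mathfrak g,\mathfrak g]$. If $\mathfrak g$ is nilpotent, this is its minimal number of generators.

**Theorem 1.1** (Theorem 4.4). *Vergne's conjecture holds. More precisely, let $\mathfrak g$ be nilpotent of dimension $n\geq2$. Then the orbit of $\mathfrak g$ has codimension*
$$\dim\operatorname{Der}\mathfrak g-\dim\mathfrak g\ \geq\ d(\mathfrak g)-1\ \geq\ 1$$
*in an irreducible subvariety of $\mathcal L_n$ consisting of solvable Lie algebras.*

This is a consequence of a result which does not involve nilpotency.

**Theorem 1.2** (Theorem 4.1 and Corollary 4.2). *Every non-perfect Lie algebra $\mathfrak g$ of dimension $n$ has an ideal $\mathfrak h$ of codimension one such that the brackets isomorphic to $\mathfrak h\rtimes_D\Bbbk$, for $D\in\operatorname{Der}\mathfrak h$, form an irreducible subset of $\mathcal L_n$ of dimension exactly $n^2-n$.*

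*In particular, every irreducible component of the variety of non-perfect, or of solvable, Lie algebras has dimension at least $n^2-n$. The corresponding statements hold in $V_<$ with $n^2-1$ in place of $n^2-n$.*

Let us indicate the idea of the proof. Varying the derivation is a classical device [Car84, GO93]. It produces a family of the stated dimension provided that only finitely many ideals of $\mathfrak g$ are isomorphic to $\mathfrak h$. The problem is therefore to choose $\mathfrak h$.

The ideals of codimension one form a projective space, and we choose one with as many derivations as possible. Its isomorphism class is then closed in this projective space. If all derivations of $\mathfrak h$ are traceless, the ample line bundle $\mathcal O(1)$ is torsion on this closed set, which must therefore be finite. If some derivation has nonzero trace, it gives a non-unimodular Lie algebra, which has only one unimodular ideal of codimension one.

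### 1.3. Further applications

Theorem 1.2 removes the hypothesis on the radical from Carles' theorem, leaving only the necessary condition that $\mathfrak g$ is not perfect.

**Theorem 1.3** (Theorem 4.5 and Proposition A.1). *If $\mathfrak g$ is rigid and not perfect, then $\dim\operatorname{Der}\mathfrak g=\dim\mathfrak g$. If moreover $d(\mathfrak g)\geq2$, then $\mathfrak g$ has trivial centre and only inner derivations. On the other hand, there is a rigid solvable Lie algebra of dimension $12$ with $d(\mathfrak g)=1$ and nonzero centre.*

The deformations behind Theorem 1.1 are linear in the parameter, so they come with an algebraization.

**Theorem 1.4** (Theorem 5.1). *Let $\mathfrak g$ be nilpotent of dimension $\geq2$. There is a flat family of enveloping algebras over $\Bbbk[t]$ whose fibre at $0$ is $\mathrm U(\mathfrak g)$, and only finitely many of its fibres are isomorphic to $\mathrm U(\mathfrak g)$ as associative algebras.*

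Our argument uses that $\Bbbk$ is algebraically closed, and we make no claim about rigidity over $\mathbb R$. Nor do we address the stronger assertion, proposed in [GO93], that every nilpotent Lie algebra is a degeneration of another one.

### 1.4. Structure of the paper

In Section 2 we introduce the varieties and bound the dimensions of their orbits from above. In Section 3 we construct families from ideals of codimension one and give two criteria for such a family to have maximal dimension. The dimension theorem and its consequences for rigidity are proved in Section 4. Section 5 treats enveloping algebras, and Appendix A contains the $12$-dimensional example.

## 2. Varieties of PBW deformations

We first set up a notation which covers $\mathcal L_n$ and $V_<$ at the same time. All varieties carry their reduced structure.

### 2.1. The polynomial algebra

Let $V$ have basis $x_1,\dots,x_n$, with $n\geq1$. The polynomial algebra has the reduction system $\{(x_jx_i,\,x_ix_j)\}_{i<j}$. Adding terms of lower degree gives relations
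$$x_jx_i=x_ix_j+\mu(x_j,x_i),\qquad \mu\colon\Lambda^2V\to V\oplus\Bbbk .$$
These define a PBW deformation exactly when $\mu$ is a Lie bracket on $V\oplus\Bbbk$ with $\Bbbk$ central. See [Sri61], and [BW20, §9.2] for the general setting.

**Notation 2.1.** Fix $K=0$ or $K=\Bbbk$, and put $W=V\oplus K$ and $m=\dim W$.

A *marked Lie algebra* is a finite-dimensional Lie algebra containing $K$ in its centre. Isomorphisms of marked Lie algebras are required to be the identity on $K$, and derivations are required to vanish on $K$. The symbols $\operatorname{Aut}$ and $\operatorname{Der}$ are understood in this sense. For a marked Lie algebra $\mathfrak g$ set
$$d(\mathfrak g)=\dim\mathfrak g/([\mathfrak g,\mathfrak g]+K),\qquad e(\mathfrak g)=\dim\operatorname{Der}\mathfrak g-\dim\mathfrak g .$$

**Definition 2.2.** Let $\mathcal L$ be the variety of Lie brackets on $W$ for which $K$ is central. Let $\mathcal L^{\mathrm{sol}}\subset\mathcal L^{\mathrm{np}}\subset\mathcal L$ be the closed subsets of solvable algebras and of algebras with $d\geq1$, respectively.

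The group
$$G=\{\gamma\in\mathrm{GL}(W)\mid\gamma|_K=\mathrm{id}\},\qquad\dim G=nm,$$
acts on $\mathcal L$ by transport of structure. A point is *rigid* if its orbit is open in $\mathcal L$.

For $K=0$ we have $\mathcal L=\mathcal L_n$ and $G=\mathrm{GL}_n$, and markings play no role. For $K=\Bbbk$ we have $\mathcal L=V_<$, and $G$ is the group of affine changes of generators. Note that $(n-1)m$ equals $n^2-n$ in the first case and $n^2-1$ in the second.

### 2.2. Dimensions of orbits

We use the following standard facts [Bor91]. An orbit is locally closed, and its boundary is a union of orbits of smaller dimension. In characteristic $0$ an orbit is isomorphic to the quotient of the group by a stabilizer. The stabilizer of $\mathfrak g\in\mathcal L$ is $\operatorname{Aut}\mathfrak g$, whose Lie algebra is $\operatorname{Der}\mathfrak g$. Hence
$$\dim G\cdot\mathfrak g=(n-1)m-e(\mathfrak g).\tag{2.1}$$

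The next estimate is of the same kind as those in [Dix55].

**Proposition 2.3.** *Let $\mathfrak g\in\mathcal L^{\mathrm{np}}$. Then $e(\mathfrak g)\geq0$. If the centre of $\mathfrak g$ is nonzero, then $e(\mathfrak g)\geq d(\mathfrak g)-1$.*

*Proof.* Put $\bar{\mathfrak g}=\mathfrak g/K$. The derivations of $\mathfrak g$ are the $1$-cocycles of $\bar{\mathfrak g}$ with values in $\mathfrak g$, and $\mathrm H^0(\bar{\mathfrak g},\mathfrak g)$ is the centre of $\mathfrak g$. Thus
$$e(\mathfrak g)=\dim\mathrm H^1(\bar{\mathfrak g},\mathfrak g)-\dim\mathrm H^0(\bar{\mathfrak g},\mathfrak g).$$
If the centre is zero, this is nonnegative. Assume from now on that the centre is nonzero.

Let $\mathfrak a=\mathfrak g/([\mathfrak g,\mathfrak g]+K)$, an abelian Lie algebra of dimension $d=d(\mathfrak g)\geq1$. The centralizer $C$ of $[\mathfrak g,\mathfrak g]$ in $\mathfrak g$ is an $\mathfrak a$-module with $\mathrm H^0(\mathfrak a,C)=\mathrm H^0(\bar{\mathfrak g},\mathfrak g)$. The inflation map $\mathrm H^1(\mathfrak a,C)\to\mathrm H^1(\bar{\mathfrak g},\mathfrak g)$ is injective. Therefore
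$$e(\mathfrak g)\geq b_1-b_0,\qquad\text{where } b_i=\dim\mathrm H^i(\mathfrak a,C).$$

Only the generalized weight space $C_0\subset C$ of weight zero contributes to this cohomology, and $C_0\neq0$. Let $B$ be the localization of the symmetric algebra $\mathrm S(\mathfrak a)$ at the origin, a regular local ring of dimension $d$. The dual $M=C_0^*$ is a nonzero $B$-module of finite length, and $\mathrm H^i(\mathfrak a,C)$ is dual to $\operatorname{Tor}^B_i(\Bbbk,M)$. So $M$ has a minimal presentation
$$B^{b_1}\to B^{b_0}\to M\to0 .$$

The ideal of $b_0\times b_0$ minors of this matrix has the same radical as the annihilator of $M$. It is thus a proper ideal of height $d\geq1$, and in particular $b_1\geq b_0$. By [EN62], a proper ideal generated by the maximal minors of a $b_0\times b_1$ matrix over a Noetherian ring has height at most $b_1-b_0+1$. Hence $b_1-b_0\geq d-1$. ∎

## 3. Ideals of codimension one

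In this section we attach a subvariety of $\mathcal L$ to each ideal of codimension one and determine when it has the largest possible dimension.

For $\mathfrak g\in\mathcal L^{\mathrm{np}}$, let $\mathbb P(\mathfrak g)$ be the projective space of nonzero linear forms on $\mathfrak g$ vanishing on $[\mathfrak g,\mathfrak g]+K$, taken up to scalars. Each $\alpha\in\mathbb P(\mathfrak g)$ defines a marked Lie algebra $\mathfrak h_\alpha=\ker\alpha$. These are exactly the ideals of codimension one containing $K$.

**Definition 3.1.** The ideal $\mathfrak h_\alpha$ is *isolated* in $\mathfrak g$ if the set
$$Z(\alpha)=\{\beta\in\mathbb P(\mathfrak g)\mid\mathfrak h_\beta\simeq\mathfrak h_\alpha\}$$
is finite.

### 3.1. Varying the derivation

Write $V=V'\oplus\Bbbk x$ and $W'=V'\oplus K$. Let $\mathfrak h$ be a marked Lie algebra of dimension $m-1$, which we identify with a bracket on $W'$. For $D\in\operatorname{Der}\mathfrak h$ let
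$$\mathfrak g_D=\mathfrak h\rtimes_D\Bbbk x\ \in\ \mathcal L$$
be the extension with $[x,y]=D(y)$ for $y\in\mathfrak h$.

**Definition 3.2.** Let $X(\mathfrak h)$ be the closure of the image of the morphism
$$F\colon G\times\operatorname{Der}\mathfrak h\to\mathcal L,\qquad(\gamma,D)\mapsto\gamma\cdot\mathfrak g_D .$$

The variety $X(\mathfrak h)$ is irreducible and $G$-stable. It lies in $\mathcal L^{\mathrm{np}}$, and it lies in $\mathcal L^{\mathrm{sol}}$ if $\mathfrak h$ is solvable. Every $\mathfrak g\in\mathcal L^{\mathrm{np}}$ belongs to $X(\mathfrak h_\alpha)$ for each $\alpha\in\mathbb P(\mathfrak g)$.

**Proposition 3.3.** *We have $\dim X(\mathfrak h)\leq(n-1)m$. Equality holds if $\mathfrak h$ is isomorphic to an isolated ideal of some $\mathfrak g\in\mathcal L^{\mathrm{np}}$.*

*Proof.* Put $\delta=\dim\operatorname{Der}\mathfrak h$. The source of $F$ is irreducible of dimension $nm+\delta$.

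Let $\mathfrak g$ be in the image of $F$. A point of $F^{-1}(\mathfrak g)$ is a derivation $D$ together with an isomorphism $\gamma\colon\mathfrak g_D\to\mathfrak g$. It determines

1. a point $\beta\in\mathbb P(\mathfrak g)$, by $\mathfrak h_\beta=\gamma(\mathfrak h)$,
2. an isomorphism $\iota=\gamma|_{\mathfrak h}\colon\mathfrak h\to\mathfrak h_\beta$,
3. a vector $v=\gamma(x)\in W\setminus\mathfrak h_\beta$.

Conversely, any such triple determines $\gamma$ and $D=\iota^{-1}\circ\operatorname{ad}v\circ\iota$. So $F^{-1}(\mathfrak g)$ is the disjoint union, over all $\beta$ with $\mathfrak h_\beta\simeq\mathfrak h$, of closed subsets isomorphic to $\operatorname{Aut}\mathfrak h\times(W\setminus\mathfrak h_\beta)$. Each of these has dimension $\delta+m$.

Thus every nonempty fibre has dimension at least $\delta+m$, which gives the inequality. If $\mathfrak h$ is isomorphic to an isolated ideal of $\mathfrak g$, then $F^{-1}(\mathfrak g)$ has dimension exactly $\delta+m$. By the theorem on the dimension of fibres, every nonempty fibre has dimension at least $nm+\delta-\dim X(\mathfrak h)$. Hence $\dim X(\mathfrak h)\geq nm-m$. ∎

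**Example 3.4.** The choice of ideal matters. Let $K=0$ and $\mathfrak g=\mathfrak b\times\Bbbk$, where $\mathfrak b$ is the non-abelian Lie algebra of dimension $2$. All ideals of codimension one but one are isomorphic to $\mathfrak b$. Since $\mathfrak b$ has only inner derivations, $X(\mathfrak b)$ is just the orbit closure of $\mathfrak g$, of dimension $5$. The remaining ideal is abelian and isolated, and it gives a family of dimension $6$.

### 3.2. The modular character

The linear form $\tau(y)=\operatorname{tr}(\operatorname{ad}y)$ on $\mathfrak g$ vanishes on $[\mathfrak g,\mathfrak g]+K$. Recall that $\mathfrak g$ is *unimodular* if $\tau=0$.

**Lemma 3.5.** *Let $\mathfrak g\in\mathcal L^{\mathrm{np}}$. The ideal $\mathfrak h_\alpha$ is unimodular if and only if $\tau$ vanishes on it. In particular, if $\tau\neq0$, then $\mathfrak h_\tau$ is isolated in $\mathfrak g$.*

*Proof.* For $y\in\mathfrak h_\alpha$, the operator $\operatorname{ad}y$ maps $\mathfrak g$ into $\mathfrak h_\alpha$. So its traces on $\mathfrak g$ and on $\mathfrak h_\alpha$ agree. If $\tau\neq0$, it follows that $\mathfrak h_\tau$ is the only unimodular ideal among the $\mathfrak h_\alpha$. ∎

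### 3.3. The determinant line bundle

The following lemma is the main step. It rests on a familiar principle from moduli theory: on an isotrivial family, a line bundle associated with a character of finite order of the automorphism group is torsion.

**Lemma 3.6.** *Let $\mathfrak g\in\mathcal L^{\mathrm{np}}$, and choose $\alpha\in\mathbb P(\mathfrak g)$ such that $\dim\operatorname{Der}\mathfrak h_\alpha$ is maximal. If every derivation of $\mathfrak h_\alpha$ has trace zero, then $\mathfrak h_\alpha$ is isolated in $\mathfrak g$.*

*Proof.* Write $\mathbb P=\mathbb P(\mathfrak g)$, $\mathfrak h=\mathfrak h_\alpha$ and $Z=Z(\alpha)$. The ideals $\mathfrak h_\beta$ are the fibres of the vector bundle $\mathcal H$ in the exact sequence
$$0\to\mathcal H\to W\otimes\mathcal O_{\mathbb P}\to\mathcal O_{\mathbb P}(1)\to0 .$$
Hence $\det\mathcal H\simeq\mathcal O_{\mathbb P}(-1)$.

Let $\mathcal L'$ and $G'$ be the variety and the group of Definition 2.2 for $W'$. Cover $\mathbb P$ by open sets $U_i$ with trivializations $\mathcal H|_{U_i}\simeq U_i\times W'$ which are the identity on $K$. The brackets on the fibres give morphisms $\nu_i\colon U_i\to\mathcal L'$. On overlaps we have
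$$\nu_i=\gamma_{ij}\cdot\nu_j,$$
where the $\gamma_{ij}\colon U_i\cap U_j\to G'$ are the transition functions of $\mathcal H$. Let $O\subset\mathcal L'$ be the orbit of $\mathfrak h$, so that $Z\cap U_i=\nu_i^{-1}(O)$.

We first show that $Z$ is closed. A point of $\overline O\setminus O$ lies in an orbit of smaller dimension, so it has more derivations than $\mathfrak h$. By the choice of $\alpha$, no $\nu_i$ takes a value in $\overline O\setminus O$. Thus $Z\cap U_i=\nu_i^{-1}(\overline O)$ is closed in $U_i$. Give $Z$ its reduced structure. Then $Z$ is a projective variety, possibly reducible, and each $\nu_i$ restricts to a morphism $Z\cap U_i\to O$.

Next we show that $\det\mathcal H$ is torsion on $Z$. The differential of the character $\det\colon\operatorname{Aut}\mathfrak h\to\Bbbk^\times$ is the trace, which vanishes by assumption. So $\det$ is trivial on the identity component, and $\det^N=1$ on $\operatorname{Aut}\mathfrak h$ for some $N\geq1$. The character $\det^N$ of $G'$ therefore descends to a nowhere vanishing regular function $f$ on $O\simeq G'/\operatorname{Aut}\mathfrak h$, which satisfies
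$$f(\gamma\cdot\nu)=\det(\gamma)^Nf(\nu)\qquad(\gamma\in G',\ \nu\in O).$$
On $Z\cap U_i\cap U_j$ this gives
$$f\circ\nu_i=\det(\gamma_{ij})^N\,(f\circ\nu_j).$$
The functions $f\circ\nu_i$ thus define a nowhere vanishing section of $(\det\mathcal H)^{\otimes N}|_Z$.

It follows that $\mathcal O_{\mathbb P}(N)|_Z$ is trivial. But $\mathcal O_{\mathbb P}(N)$ has positive degree on every projective curve in $\mathbb P$. So $Z$ contains no curve and is finite. ∎

## 4. Dimensions and rigidity

We can now prove the main results.

### 4.1. The dimension theorem

**Theorem 4.1.** *For every $\mathfrak g\in\mathcal L^{\mathrm{np}}$ there is $\alpha\in\mathbb P(\mathfrak g)$ such that*
$$\dim X(\mathfrak h_\alpha)=(n-1)m .$$
*The orbit of $\mathfrak g$ has codimension $e(\mathfrak g)$ in $X(\mathfrak h_\alpha)$.*

*Proof.* By Proposition 3.3, it suffices to find $\alpha$ such that $\mathfrak h_\alpha$ is isomorphic to an isolated ideal of some point of $\mathcal L^{\mathrm{np}}$. This point need not be $\mathfrak g$ itself.

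If $\mathfrak g$ is not unimodular, take $\alpha=\tau$ and apply Lemma 3.5.

Now let $\mathfrak g$ be unimodular. Choose $\alpha$ with $\dim\operatorname{Der}\mathfrak h_\alpha$ maximal, and put $\mathfrak h=\mathfrak h_\alpha$. If all derivations of $\mathfrak h$ are traceless, then $\mathfrak h$ is isolated in $\mathfrak g$ by Lemma 3.6.

Otherwise, let $D$ be a derivation of $\mathfrak h$ with $\operatorname{tr}D\neq0$. By Lemma 3.5 applied to $\mathfrak g$, the ideal $\mathfrak h$ is unimodular. Hence the modular character of $\mathfrak g_D$ vanishes on $\mathfrak h$, and it takes the value $\operatorname{tr}D\neq0$ on $x$. By Lemma 3.5 applied to $\mathfrak g_D$, the ideal $\mathfrak h$ is isolated in $\mathfrak g_D$.

The last assertion follows from (2.1). ∎

**Corollary 4.2.** *Every irreducible component of $\mathcal L^{\mathrm{np}}$ and of $\mathcal L^{\mathrm{sol}}$ has dimension at least $(n-1)m$.*

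*Proof.* Take a point $\mathfrak g$ lying on the given component and on no other. The variety $X(\mathfrak h_\alpha)$ of Theorem 4.1 is irreducible and contains $\mathfrak g$. It lies in $\mathcal L^{\mathrm{np}}$, and in $\mathcal L^{\mathrm{sol}}$ if $\mathfrak g$ is solvable. So it is contained in the given component. ∎

This proves Theorem 1.2.

**Remark 4.3.** The bound is attained by every rigid non-perfect algebra, by Theorem 4.5 below. It fails for perfect algebras. The Lie algebra $\mathfrak{sl}_2\ltimes\Bbbk^2$ has vanishing adjoint $\mathrm H^2$ and a $6$-dimensional algebra of derivations. So its orbit closure is a component of $\mathcal L_5$ of dimension $19<20$.

### 4.2. Vergne's conjecture

**Theorem 4.4.** *Let $\mathfrak g\in\mathcal L$ be nilpotent and let $n\geq2$. Then the orbit of $\mathfrak g$ has codimension*
$$e(\mathfrak g)\geq d(\mathfrak g)-1\geq1$$
*in an irreducible subvariety of $\mathcal L^{\mathrm{sol}}$. In particular, this orbit is open neither in $\mathcal L^{\mathrm{sol}}$ nor in $\mathcal L$.*

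*Proof.* The nilpotent Lie algebra $\mathfrak g/K$ is generated by $d(\mathfrak g)$ elements and has dimension $n\geq2$. Hence $d(\mathfrak g)\geq2$. The centre of $\mathfrak g$ is nonzero, so Proposition 2.3 gives $e(\mathfrak g)\geq d(\mathfrak g)-1$.

By Theorem 4.1, the orbit has codimension $e(\mathfrak g)$ in some $X(\mathfrak h_\alpha)\subset\mathcal L^{\mathrm{sol}}$. A subset of positive codimension in an irreducible variety is not open in it. ∎

For $K=0$ this is Theorem 1.1.

### 4.3. The structure of rigid algebras

**Theorem 4.5.** *Let $\mathfrak g\in\mathcal L^{\mathrm{np}}$ be rigid.*

1. *We have $\dim\operatorname{Der}\mathfrak g=\dim\mathfrak g$, and the orbit of $\mathfrak g$ has dimension $(n-1)m$.*
2. *If $K=0$ and $d(\mathfrak g)\geq2$, then $\mathfrak g$ has trivial centre and all its derivations are inner.*
3. *If $K=\Bbbk$, then $d(\mathfrak g)=1$.*

*Proof.* The orbit is open in the irreducible variety $X(\mathfrak h_\alpha)$ of Theorem 4.1. So $e(\mathfrak g)=0$, which proves (1).

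By Proposition 2.3, either the centre is zero or $d(\mathfrak g)=1$. For $K=\Bbbk$ the centre contains $K$, which proves (3). Under the hypotheses of (2) the centre is zero. The inner derivations then form a subspace of $\operatorname{Der}\mathfrak g$ of dimension $\dim\mathfrak g$, which is all of $\operatorname{Der}\mathfrak g$ by (1). ∎

For Lie algebras with non-nilpotent radical, (1) and (2) go back to Carles [Car84]. Part (3) says that a PBW deformation of the polynomial algebra with $d\geq2$ is never rigid in $V_<$.

## 5. Algebraizations

In this section $K=0$. The equivalence relation on $V_<$ used in [BW20] is isomorphism of associative algebras, which is a priori coarser than the action of $G$. We show that the deformations of Theorem 4.4 remain nontrivial for this relation.

We need two known results. Suppose that $\mathfrak g$ and $\mathfrak g'$ are Lie algebras with $\mathrm U(\mathfrak g)\simeq\mathrm U(\mathfrak g')$ as associative algebras.

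- If $\mathfrak g$ is nilpotent, then so is $\mathfrak g'$ (Riley–Usefi [RU07]).
- If both are nilpotent and the characteristic is $0$, then $\mathfrak g\simeq\mathfrak g'$ (Campos–Petersen–Robert-Nicoud–Wierstra [CPRW24]).

**Theorem 5.1.** *Let $\mathfrak g$ be nilpotent of dimension $\geq2$. There are an ideal $\mathfrak h\subset\mathfrak g$ of codimension one and derivations $D_0,D_1$ of $\mathfrak h$ such that the Ore extension*
$$\widetilde A=\mathrm U(\mathfrak h)[t][x;\,D_0+tD_1]$$
*has the following properties.*

1. *It is free over $\Bbbk[t]$, and $\widetilde A/(t)\simeq\mathrm U(\mathfrak g)$.*
2. *For all but finitely many $\lambda\in\Bbbk$, the algebra $\widetilde A/(t-\lambda)$ is not isomorphic to $\mathrm U(\mathfrak g)$.*

*Proof.* Let $\mathfrak h$ be the ideal of Theorem 4.1, and write $\mathfrak g\simeq\mathfrak g_{D_0}$. The orbit closure $Y$ of $\mathfrak g$ is a proper closed $G$-stable subset of $X(\mathfrak h)$. So there is $D\in\operatorname{Der}\mathfrak h$ with $\mathfrak g_D\notin Y$. Put $D_1=D-D_0$.

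By the PBW theorem, $\widetilde A$ is free over $\Bbbk[t]$ and its fibre at $\lambda$ is $\mathrm U(\mathfrak g_{D_0+\lambda D_1})$. The set of $\lambda$ with $\mathfrak g_{D_0+\lambda D_1}\in Y$ is closed and does not contain $1$, so it is finite. For any other $\lambda$ the Lie algebra $\mathfrak g_{D_0+\lambda D_1}$ is not isomorphic to $\mathfrak g$. By the two results above, its enveloping algebra is not isomorphic to $\mathrm U(\mathfrak g)$. ∎

## Appendix A. A rigid solvable Lie algebra with nonzero centre

We show that the condition $d(\mathfrak g)\geq2$ in Theorem 4.5 (2) cannot be dropped, even for solvable Lie algebras.

Let $\mathfrak n_+$ have basis $e_1,\dots,e_5$ and nonzero brackets
$$[e_1,e_j]=e_{j+1}\quad(j=2,3,4),\qquad[e_2,e_3]=e_5 .$$
Let $\mathfrak n_-$ be a second copy with basis $f_1,\dots,f_5$. Give $e_j$ weight $j$ and $f_j$ weight $-j$, and let $D_\pm$ be the grading derivation of $\mathfrak n_\pm$. Put
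$$\mathfrak m=\mathfrak n_+\times\mathfrak n_-,\qquad\eta_i=e_i^*\wedge f_i^*\quad(i=1,2),\qquad\omega=\eta_1+\eta_2 .$$
Let $\mathfrak n=\mathfrak m\oplus\Bbbk z$ be the central extension defined by $\omega$, with $z$ of weight $0$. Finally, let $\mathfrak g=\Bbbk t\ltimes\mathfrak n$, where $t$ acts by the grading. Then $\mathfrak g$ is solvable of dimension $12$, the element $z$ is central, and $[\mathfrak g,\mathfrak g]=\mathfrak n$.

**Proposition A.1.** *We have $\mathrm H^2(\mathfrak g,\mathfrak g)=0$. Hence $\mathfrak g$ is rigid by [NR67].*

*Proof.* A subscript denotes the weight. By the Hochschild–Serre spectral sequence,
$$\mathrm H^2(\mathfrak g,\mathfrak g)\simeq\mathrm H^2(\mathfrak n,\mathfrak g)_0\oplus\mathrm H^1(\mathfrak n,\mathfrak g)_0 .$$

*Step 1: the algebra $\mathfrak n_+$.* In weight $0$, the spaces of adjoint $1$-cochains and $2$-cochains have dimensions $5$ and $4$. The derivations of weight $0$ are the multiples of $D_+$. Hence
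$$\mathrm H^1(\mathfrak n_+,\mathfrak n_+)_0=\Bbbk D_+,\qquad\mathrm H^2(\mathfrak n_+,\mathfrak n_+)_0=0 .$$

A derivation of weight $-2$ kills the generators $e_1,e_2$ and is zero. A derivation of weight $-1$ sends $e_1$ to $0$ and $e_2$ to some $ce_1$. It then kills $e_3,e_4,e_5$, and the relation $[e_2,e_3]=e_5$ forces $c=0$.

We claim that $e_i^*\smile D_+\neq0$ in $\mathrm H^2(\mathfrak n_+,\mathfrak n_+)$ for $i=1,2$. Otherwise there is a linear map $Y$, with $Ye_j=y_je_{j-i}$ for $j>i$ and $Ye_j=0$ for $j\leq i$, such that
$$Y[a,b]-[Ya,b]-[a,Yb]=e_i^*(a)D_+b-e_i^*(b)D_+a .$$

- For $i=1$, the pairs $(e_1,e_j)$ with $j=2,3,4$ give $y_3=2$, $y_4=5$ and $y_5=9$. The pair $(e_1,e_5)$ gives $y_5=-5$.
- For $i=2$, the pairs $(e_1,e_j)$ with $j=2,3,4$ give $y_3=-1$ and $y_4=y_5=0$. The pair $(e_2,e_3)$ gives $y_3+y_5=3$.

Both cases are contradictory, which proves the claim. The same statements hold for $\mathfrak n_-$ with the weights reversed.

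*Step 2: the product $\mathfrak m$.* The centre of $\mathfrak n_+$ has weight $5$. The groups $\mathrm H^q(\mathfrak n_-,\Bbbk)$ have positive weights for $q>0$, namely $1$ and $2$ for $q=1$. By Step 1, the Künneth formula and symmetry,
$$\mathrm H^0(\mathfrak m,\mathfrak m)_0=0,\qquad\mathrm H^1(\mathfrak m,\mathfrak m)_0=\langle D_+,D_-\rangle,\qquad\mathrm H^2(\mathfrak m,\mathfrak m)_0=0,$$
and the four classes $\eta_i\smile D_\pm$ are linearly independent in $\mathrm H^3(\mathfrak m,\mathfrak m)$. Also $\mathrm H^1(\mathfrak m,\Bbbk)_0=0$ and $\mathrm H^2(\mathfrak m,\Bbbk)_0=\langle\eta_1,\eta_2\rangle$.

*Step 3: the central extension.* For an $\mathfrak m$-module $M$ we have the Gysin sequence
$$\mathrm H^{q-2}(\mathfrak m,M)\xrightarrow{\ \omega\ }\mathrm H^q(\mathfrak m,M)\to\mathrm H^q(\mathfrak n,M)\to\mathrm H^{q-1}(\mathfrak m,M)\xrightarrow{\ \omega\ }\mathrm H^{q+1}(\mathfrak m,M).$$
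With $M=\Bbbk$ and $M=\mathfrak m$ it gives
$$\begin{aligned}\mathrm H^1(\mathfrak n,\Bbbk)_0&=0,&\mathrm H^2(\mathfrak n,\Bbbk)_0&=\langle\eta_1,\eta_2\rangle/\langle\omega\rangle,\\ \mathrm H^1(\mathfrak n,\mathfrak m)_0&=\langle D_+,D_-\rangle,&\mathrm H^2(\mathfrak n,\mathfrak m)_0&=0 .\end{aligned}$$
Moreover, $\eta_1\smile(D_++D_-)$ is not in the span of the classes $\omega\smile D_\pm$. So it is nonzero in $\mathrm H^3(\mathfrak n,\mathfrak m)$.

*Step 4: the coefficients.* Consider the sequence $0\to\Bbbk z\to\mathfrak n\to\mathfrak m\to0$. The connecting map $\mathrm H^1(\mathfrak n,\mathfrak m)_0\to\mathrm H^2(\mathfrak n,\Bbbk)_0$ sends $D_+$ to $\pm(\eta_1+2\eta_2)$, so it is surjective. Hence $\mathrm H^2(\mathfrak n,\mathfrak n)_0=0$, and $\mathrm H^1(\mathfrak n,\mathfrak n)_0$ is one-dimensional, spanned by $\operatorname{ad}t$.

Now consider $0\to\mathfrak n\to\mathfrak g\to\Bbbk\to0$. Its connecting map is the cup product with $\operatorname{ad}t$, up to sign. It maps $\mathrm H^0(\mathfrak n,\Bbbk)$ onto $\mathrm H^1(\mathfrak n,\mathfrak n)_0$. Since $\mathrm H^1(\mathfrak n,\Bbbk)_0=0$, we get $\mathrm H^1(\mathfrak n,\mathfrak g)_0=0$.

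The connecting map is also injective on $\mathrm H^2(\mathfrak n,\Bbbk)_0$. Indeed, this space is spanned by $\eta_1$, and $\eta_1\smile\operatorname{ad}t$ has nonzero image in $\mathrm H^3(\mathfrak n,\mathfrak m)$ by Step 3. Since $\mathrm H^2(\mathfrak n,\mathfrak n)_0=0$, we get $\mathrm H^2(\mathfrak n,\mathfrak g)_0=0$. ∎

Together with Theorem 4.5, this proves Theorem 1.3.
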